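\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\numberwithin{equation}{section}

\def\A{\mathbb{A}}
\def\C{\mathbb{C}}
\def\F{\mathbb{F}}
\def\G{\mathbb{G}}
\def\P{\mathbb{P}}
\def\Q{\mathbb{Q}}
\def\Z{\mathbb{Z}}
\def\O{\mathcal{O}}
\def\sC{\mathcal{C}}
\def\sD{\mathcal{D}}
\def\sK{\mathcal{K}}
\def\sL{\mathcal{L}}
\def\sM{\mathcal{M}}
\def\sN{\mathcal{N}}
\def\sP{\mathcal{P}}
\def\sQ{\mathcal{Q}}
\def\sR{\mathcal{R}}
\def\sS{\mathcal{S}}
\def\sT{\mathcal{T}}
\def\g{\mathfrak{g}}
\def\p{\mathfrak{p}}
\def\tY{\tilde{Y}}
\def\tZ{\tilde{Z}}
\def\one{\mathbf{1}}
\def\la{\langle}
\def\ra{\rangle}
\def\sHom{R\mathcal{H}om}
\newcommand{\Pic}{\operatorname{Pic}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\im}{\operatorname{im}}

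\begin{document}

\title{Stratified flops over the integers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct Cohen--Macaulay kernels which induce derived equivalences across stratified Mukai and Atiyah flops of every Lie type, over $\Z$ and hence in every characteristic. In types $A$, $D$ and $E_{6,I}$ the kernel is the pushforward of an explicit line bundle.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Overview}

Our aim is to give kernels for the derived equivalences attached to stratified flops, with no restriction on the Lie type or on the base.

Let $P$ and $Q$ be parabolic subgroups of a semisimple group $G$ which share a Levi subgroup. Over $\C$ the cotangent bundles $T^*(G/P)$ and $T^*(G/Q)$ are birational, and so are their natural deformations. We call these maps stratified Mukai and Atiyah flops respectively. By work of Namikawa \cite{N3} and Fu \cite{F}, the flops between Springer resolutions are built from four basic types: $A$ (Grassmannians), $D$ (spinor varieties), $E_{6,I}$ and $E_{6,II}$.

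All these spaces are defined over $\Z$, so one can ask for a single kernel which works in every characteristic. Small primes are a real difficulty. For instance, in type $E_{6,II}$ there is a coroot which vanishes on the whole base of the deformation in characteristic $2$, so that no deformation parameter is regular there.

\subsection{Stratified Mukai and Atiyah flops}

For projective spaces the structure sheaf of the fibre product induces an equivalence \cite{K1,N1}. This fails for $\G(2,4)$ \cite{N2}, where Kawamata found a corrected functor \cite{K2}. Cautis, Kamnitzer and Licata \cite{CKL} obtained equivalences for all complex Grassmannians. Cautis \cite[Theorems 3.8 and 4.1]{C1} then made their kernel explicit and extended it to the Atiyah flop. His kernel is the rank one sheaf
\begin{equation}\label{eq:cautis}
j_*\O_{\tZ^o}\Big(\sum_l \binom{l+1}{2}[Z_l^o]\Big),
\end{equation}
where $\tZ^o$ is an open subset of the graph closure and the $Z^o_l$ are the components of its central fibre.

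Cautis, Dodd and Kamnitzer \cite{CDK} recognized the kernel of \cite{CKL} as the associated graded of a Hodge module, and conjectured an analogue for cominuscule flag varieties over $\C$. Kaledin \cite{Kal} constructs equivalences of symplectic resolutions in characteristic zero, locally over the base, from tilting bundles. For full flag varieties there is the braid group action of Riche and Bezrukavnikov--Riche \cite{R,BR}, whose kernels are shown in \cite{BR} to be Cohen--Macaulay when the characteristic is zero or exceeds the Coxeter number. Grassmannian flops, which form a different family, are studied over arbitrary bases in \cite{JZ}.

Our main result (Theorem \ref{thm:main}) covers every $G$, every pair $P,Q$ and the full deformation space, over $\Z$. To each generic rational character of the Levi subgroup it attaches a rank one Cohen--Macaulay sheaf on the graph closure. This sheaf is flat over the base of the deformation and induces an equivalence after any base change. For a fixed character, the kernels of any two successive flops compose to the kernel of the composite flop. In particular
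$$D^b(T^*(G/P))\cong D^b(T^*(G/Q))$$
over every field, by a kernel which is a Cohen--Macaulay sheaf (Corollary \ref{cor:mukai}).

Our second result (Theorem \ref{thm:formula}) identifies this sheaf in three of the four basic types. Formula (\ref{eq:cautis}) remains valid over $\Z$ and over every field. Its coefficients become $l^2$ in type $D$, and $0,1,5$ in type $E_{6,I}$.

The construction starts from the kernels of \cite{R,BR} for simple reflections, and is modelled on the intertwining functors for twisted $\sD$-modules. The link with logarithmic forms is suggested by \cite{CDK}. In place of Hodge theory we use Petrov's discovery \cite{P} that a Frobenius splitting decomposes the de Rham complex, for every prime and in every dimension. Applied to Bott--Samelson varieties, it shows that a certain convolution is a sheaf. This sheaf then descends from $G/B$ to $G/P$.

\subsection{Outline}

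Section \ref{sec:prelim} introduces the varieties and the vanishing theorem that we need. In section \ref{sec:BS} we prove that the Bott--Samelson kernels are Cohen--Macaulay. Section \ref{sec:main} contains the main theorem and section \ref{sec:formula} the explicit formula. In section \ref{sec:remarks} we compare with \cite{C1}, discuss families and say what remains open.

\section{Preliminaries}\label{sec:prelim}

\subsection{Notation}

Schemes and products are over $\Z$ unless we say otherwise. We write $D^b(Y)$ for the bounded derived category of coherent sheaves. Functors are derived, except for $j_*$ when $j$ is an open embedding.

A \emph{kernel} on $Y_0\times Y_1$ is a perfect complex whose support is proper over both factors. It induces a functor $D^b(Y_1)\to D^b(Y_0)$. Composition corresponds to the convolution
$$\sP*\sQ=\pi_{02*}(\pi_{01}^*\sP\otimes\pi_{12}^*\sQ),$$
whose unit $\one$ is the structure sheaf of the diagonal. If the $Y_i$ are smooth over a base, one defines relative kernels in the same way on fibre products. Relative convolution commutes with base change and with pushforward to the absolute product.

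\subsection{Varieties}\label{sec:varieties}

Let $G$ be a split, simply connected, semisimple group over $\Z$, with Lie algebra $\g$, a Borel subgroup $B$ and a maximal torus $T\subset B$. Denote by $\Lambda$ the weight lattice, by $\Pi$ the simple roots, by $W$ the Weyl group and by $\rho$ the sum of the fundamental weights. We identify a simple root with its reflection when using it as an index.

A subset $I\subset\Pi$ determines a root subsystem $\Phi_I$, a parabolic subgroup $P_I$ with character lattice $\Lambda_I\subset\Lambda$, and a flag variety $X_I=G/P_I$. We omit the subscript when $I$ is empty, and write $q_I:X\to X_I$ for the projection. Line bundles $\O(\mu)$ on $X$ are labelled so that $\O(\rho)$ is ample and $\omega_X=\O(-2\rho)$.

For a simple reflection $s=s_\alpha$ let $\Sigma_s=X\times_{X_s}X$, with diagonal divisor $\Delta$. Then
\begin{equation}\label{eq:basic}
\O(-s\mu,\mu)\cong\O(\la\mu,\alpha^\vee\ra\Delta),\qquad
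\omega_{\Sigma_s/X}(\Delta)\cong\O(\rho,-\rho),
\end{equation}
where $\omega_{\Sigma_s/X}$ refers to the first projection. Indeed, in each case the two sides have the same bidegree over $X_s$ and the same restriction to $\Delta$.

To a reduced expression $w=s_1\cdots s_m$, with $s_i=s_{\alpha_i}$, we attach the Bott--Samelson variety
$$\Sigma=\{(x_0,\dots,x_m)\in X^{m+1}:(x_{i-1},x_i)\in\Sigma_{s_i}\text{ for all }i\}.$$
It is smooth, and the divisors $D_i=\{x_{i-1}=x_i\}$ form a simple normal crossing divisor $D$. The roots $\gamma_i=s_m\cdots s_{i+1}\alpha_i$ are distinct and are exactly the positive roots that $w$ makes negative. For $\mu\in\Lambda\otimes\Q$ put
$$D^\mu=\sum_i\la\mu,\gamma_i^\vee\ra D_i.$$
Multiplying together the isomorphisms (\ref{eq:basic}) gives, for $\mu\in\Lambda$,
\begin{equation}\label{eq:BS}
\O(D^\mu)\cong x_0^*\O(-w\mu)\otimes x_m^*\O(\mu),\qquad
\omega_\Sigma(D)\cong x_0^*\O(-\rho)\otimes x_m^*\O(-\rho).
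\end{equation}
The first formula also applies to initial segments of the word. Since $\bigotimes_i x_i^*\O(\rho)$ is ample, it follows that some divisor $H_0$ supported on $D$ is ample relative to $x_0:\Sigma\to X$.

\subsection{Deformed varieties}

Let $\p_I'\subset\p_I$ be the common kernel of the differentials of the characters of $P_I$. It is the direct summand spanned by the root spaces in $\p_I$ and the coroots $h_\alpha$ with $\alpha\in I$. Define
$$\tY_I=\{(gP_I,\xi)\in X_I\times\g^*:(g^{-1}\xi)|_{\p_I'}=0\},\qquad A_I=\Lambda_I\otimes\A^1=(\p_I/\p_I')^*.$$
Then $\tY_I$ is a vector bundle over $X_I$, and its total space has trivial canonical bundle. Restricting $g^{-1}\xi$ to $\p_I$ gives a smooth map $a:\tY_I\to A_I$ whose fibre over $0$ is $T^*X_I$.

Suppose that $I,J\subset\Pi$ and $w\in W$ satisfy $w(J)=I$. Up to conjugation, $(P_I,wP_Jw^{-1})$ is the general pair of parabolic subgroups with a common Levi subgroup. We identify $A_J$ with $A_I$ through $w$. The generic point of $A_J$ has characteristic zero, and over it both $\tY_I$ and $\tY_J$ map isomorphically by $\xi$ onto the same semisimple coadjoint orbit. The resulting birational map $\tY_J\dashrightarrow\tY_I$ is the \textbf{stratified Atiyah flop}. We denote the closure of its graph by
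$$\tZ_w\subset\tY_I\times_{A_J}\tY_J.$$
The central fibres $T^*X_I$ and $T^*X_J$ are the two sides of the \textbf{stratified Mukai flop}.

Finally, let $C_I=X\times_{X_I}\tY_I$. It is a closed subscheme of $\tY$ and a bundle of flag varieties over $\tY_I$. We use the kernel
$$\sC_I=\O_{C_I}\otimes\O(-\rho)\quad\text{on }\tY\times\tY_I.$$
The functor $\sC_I*(-)$ is pullback along this bundle, followed by a closed embedding and a twist. Hence \emph{it is exact, and it is fully faithful on coherent sheaves}.

\subsection{A vanishing theorem}

In this subsection $\Sigma$ is any smooth variety of dimension $n$ over $\F_p$, and $D$ is any simple normal crossing divisor on it. Recall that $\Sigma$ is Frobenius split if $\O\to F_*\O$ has an $\O$-linear left inverse.

For $D=0$ the next lemma is part of \cite[Theorem 1.1]{P}. See \cite{IY} for related logarithmic statements. We include a proof, in the spirit of the argument with differential operators that \cite{P} attributes to Vologodsky.

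\begin{Lemma}\label{lem:decomp}
If $\Sigma$ is Frobenius split then $F_*\Omega^\bullet(\log D)\cong\bigoplus_i\Omega^i(\log D)[-i]$ in $D^b(\Sigma)$.
\end{Lemma}

\begin{proof}
Let $\Theta$ be the Lie algebroid of logarithmic vector fields and $\sD$ its enveloping algebra. The $p$-curvature, given by $g\mapsto g^p$ and $\theta\mapsto\theta^p-\theta^{[p]}$, is a homomorphism from $\sS=\operatorname{Sym}_\O\Theta$ to the centre of $\sD$. The $\sD$-module $\O$ restricts to the $\sS$-module $F_*\O$, on which $\Theta$ acts by zero. Consider
\begin{multline*}
F_*\Omega^\bullet(\log D)\cong\sHom_\sD(\O,\O)\longrightarrow\sHom_\sS(F_*\O,F_*\O)\\
\longrightarrow\sHom_\sS(\O,\O)\cong\bigoplus_i\Omega^i(\log D)[-i].
\end{multline*}
The two isomorphisms come from the Spencer and Koszul resolutions. The first arrow is restriction, and the second is induced by the splitting $\O\to F_*\O\to\O$. We check locally that the composite is a quasi-isomorphism.

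Choose coordinates $t_i$ adapted to $D$. If $t_i$ defines a component of $D$, put $\theta_i=t_i\partial_i$ and $\omega_i=dt_i/t_i$. Otherwise put $\theta_i=\partial_i$ and $\omega_i=t_i^{p-1}dt_i$. By the Cartier isomorphism \cite[Theorem 7.2]{Katz}, the cohomology of the source is the exterior algebra on the $\omega_i$. The class $\omega_i$ is the extension with connection $\nabla e_1=0$, $\nabla e_2=\omega_ie_1$. Its $p$-curvature along $\theta_j$ sends $e_2$ to
$$\big(\theta_j^{p-1}(\omega_i(\theta_j))-\omega_i(\theta_j^{[p]})\big)e_1=-\delta_{ij}e_1.$$
So restriction takes $\omega_i$ to $\pm\,\mathrm{id}\otimes\theta_i^*$ in
$$\mathcal{E}xt^\bullet_\sS(F_*\O,F_*\O)=\mathcal{E}nd(F_*\O)\otimes\Omega^\bullet(\log D).$$
Restriction respects Yoneda products, and the second arrow takes $\mathrm{id}\otimes\eta$ to $\eta$. Thus the composite takes a basis of the cohomology to a basis.
\end{proof}

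The passage to $\Q$-divisors follows Deligne--Illusie \cite{DI} and Hara \cite{H}.

\begin{Proposition}\label{prop:vanishing}
Let $\pi:\Sigma\to V$ be a projective morphism, and suppose that $\Sigma$ is Frobenius split locally over $V$. If $H$ is a $\pi$-ample $\Q$-divisor supported on $D$ then
$$R^q\pi_*\big(\Omega^i(\log D)(\lfloor H\rfloor)\big)=0\quad\text{for }i+q>n.$$
\end{Proposition}

\begin{proof}
We may assume that $V$ is affine and $\Sigma$ is split. The coefficients of $\lfloor pH\rfloor-p\lfloor H\rfloor$ lie between $0$ and $p-1$. Therefore the inclusion
$$\Omega^\bullet(\log D)(p\lfloor H\rfloor)\subset\Omega^\bullet(\log D)(\lfloor pH\rfloor)$$
is a quasi-isomorphism. Indeed, locally both sides are tensor products of complexes in one variable, and the added terms $t^e\mapsto e\,t^e\,dt/t$ have $p\nmid e$. Lemma \ref{lem:decomp} and the projection formula now give
$$\bigoplus_{i+q=r}H^q\big(\Omega^i(\log D)(\lfloor H\rfloor)\big)\cong\mathbb{H}^r\big(\Omega^\bullet(\log D)(\lfloor pH\rfloor)\big).$$
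So the claim for $pH$ implies the claim for $H$. Since $i+q>n$ forces $q>0$ for the nonzero sheaves, the claim for $p^eH$ with $e\gg0$ is Serre vanishing.
\end{proof}

\section{Bott--Samelson kernels}\label{sec:BS}

\subsection{The varieties $Z_s$}

For a simple reflection $s=s_\alpha$ write $Z_s\subset\tY\times\tY$ for the graph closure, with projections $p_0$ and $p_1$. The results of this subsection are essentially contained in \cite{R,BR}. We give the proofs because we need them at every prime.

\begin{Lemma}\label{lem:Zs}
The scheme $Z_s$ is a vector bundle over $\Sigma_s$. Each $p_i$ is the blowup of the smooth codimension two subscheme $C_s\subset\tY$, with exceptional divisor $E=C_s\times_{\tY_s}C_s$. The function $\la a,\alpha^\vee\ra$ on $Z_s$ has divisor $\Delta+E$, where $\Delta$ is pulled back from $\Sigma_s$. The map $Z_s\to A$ is flat with reduced fibres.
\end{Lemma}

\begin{proof}
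The flop preserves $\xi$ and the point of $X_s$. Since $G$ is simply connected, the subalgebra $\mathfrak{sl}_2$ attached to $\alpha$ is a direct summand of the $\Z$-module $\g$. Identify $\mathfrak{sl}_2^*$ with $\mathfrak{gl}_2$ modulo scalars. Locally over $X_s$, and up to a smooth factor, $\tY$ is then
$$\{(\ell,u)\in\P^1\times\mathfrak{gl}_2:\im u\subset\ell\}.$$
This is the total space of $\O(-1)^{\oplus2}$. Here $C_s=\{u=0\}$ and $\la a,\alpha^\vee\ra=\pm\tr u$. The flop replaces $\ell$ by $\ker u$, so $Z_s$ is
$$\{(\ell_0,\ell_1,u):\im u\subset\ell_0,\ u\ell_1=0\},$$
the total space of $\O(-1,-1)$. This proves the first three claims.

Both $\Delta\cong\tY|_{A_s}$ and $E$ are smooth over $A_s$ of relative dimension $2\dim X$, and their intersection $C_s$ has smaller relative dimension. So $Z_s\to A$ is an equidimensional map of regular schemes. It is therefore flat with Cohen--Macaulay fibres. These are generically reduced, hence reduced.
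\end{proof}

\begin{Lemma}\label{lem:simple}
\begin{enumerate}
\item For $e\in\Z$ we have $\O_{Z_s}(e\Delta)*\O_{Z_s}(-(e+1)\Delta)\cong\one$.
\item If $s\in J$ then $\O_{Z_s}*\sC_J\cong\sC_J[1]$.
\end{enumerate}
\end{Lemma}

\begin{proof}
(1) By (\ref{eq:basic}) we may assume $e=0$. Locally the blowup is a divisor in $\tY\times\P^1$, and its pullback to $Z_s\times\P^1$ is a divisor with two reduced components. So the fibre product $Z_s\times_{\tY}Z_s$ is Tor-independent, and it is the union of $Z_s$ and $E\times_{C_s}E$ along $E$. Twisting by $\O(-\Delta)$ from the second factor gives
$$0\to\O_{Z_s}(-E-\Delta)\to\O_{Z_s\times_{\tY}Z_s}(-\Delta)\to\O_{E\times_{C_s}E}(-\Delta)\to0.$$
The last term has degree $-1$ on the $\P^1$ contracted by $\pi_{02}$, so its pushforward vanishes. The first term is isomorphic to $\O_{Z_s}$ and pushes forward to $\one$.

(2) Since $\sC_J$ is the convolution of $\sC_s$ with the structure sheaf of $X_s\times_{X_J}\tY_J$, we may assume $J=\{s\}$. By (1) it suffices to show that $\O_{Z_s}(-\Delta)*\sC_s\cong\sC_s[-1]$.

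The complex $p_1^*\O_{C_s}$ has two cohomology sheaves. They are $\O_E$ in degree $0$ and $\O_E(E)\otimes p_1^*\det N_{C_s}^\vee$ in degree $-1$. The latter has degree $1$ on the fibres of $p_0:E\to C_s$. We must twist by
$$\O(-\Delta)\otimes\O(0,-\rho)\cong\omega_{\Sigma_s/X}\otimes\O(-\rho,0)$$
and push forward along these fibres. The sheaf in degree $-1$ then contributes nothing, while $\O_E$ contributes $\O_{C_s}(-\rho)[-1]$.
\end{proof}

\subsection{The kernels $\sT_w^\lambda$}

Fix $\lambda\in\Lambda\otimes\Q$ and a reduced expression $\underline w=(s_1,\dots,s_m)$ of $w$. Define
$$\sT^\lambda_{\underline w}=\O_{Z_{s_1}}(e_1\Delta)*\dots*\O_{Z_{s_m}}(e_m\Delta),\qquad e_i=\lfloor\la\lambda,\gamma_i^\vee\ra\rfloor.$$
The following proposition is the main step of the paper.

\begin{Proposition}\label{prop:CM}
Suppose that $w(J)$ consists of positive roots and that $\lambda\in\Lambda_J\otimes\Q$. Then $\sM=\sT^\lambda_{\underline w}*\sC_J$ is a Cohen--Macaulay sheaf, flat over $A_J$.
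\end{Proposition}

\begin{proof}
Each $Z_s$ is flat over $A$ and $C_J$ lies over $A_J$. So we can compute $\sM$ by restricting all the factors to $A_J$ and convolving relative to $A_J$. This exhibits $\sM$ as a perfect complex on $\tY\times_A\tY_J$, where $\tY_J$ maps to $A$ by $w\circ a$. This scheme is a vector bundle over $V=X\times X_J$. It is smooth over $A_J$ of relative dimension $2d$, where $d$ is the relative dimension of $V$ over $\Z$.

In the first two steps we fix a prime $p$ and work over the point $0\in A_J(\F_p)$. Let $\sM_0$ be the derived restriction of $\sM$ to the zero section $V_{\F_p}$. Put $n=\dim\Sigma_{\F_p}$ and $\pi=(x_0,q_Jx_m):\Sigma\to V$. For a divisor $Q$ on $\Sigma$ write
$$\sR_i(Q)=\pi_*\big(\Omega^{n-i}(\log D)(Q)\big)[i].$$

{\bf Step 1.} We show that $\sM_0$ is an iterated extension of the objects $\sR_i(\lfloor D^\lambda\rfloor)\otimes\O(\rho,0)$ for $0\le i\le n$.

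On the preimage of $\Sigma_s$ in $T^*X\times T^*X$, the difference $\xi_0-\xi_1$ of the tautological covectors is a section of $\Omega^1_{\Sigma_s}(\log\Delta)$. Trivialize $X\to X_s$ locally, with fibre coordinate $z$ and dual coordinate $\zeta$. The section vanishes where the components along $X_s$ agree and
$$\zeta_0-\zeta_1=\zeta_0(z_0-z_1)=0.$$
So it is a regular section, and by Lemma \ref{lem:Zs} its zero scheme is the fibre of $Z_s$ over $0$. Likewise, over the graph of $q_J$, the fibre of $C_J\subset\tY\times\tY_J$ is cut out by the difference of the two covectors, which is a regular section of $\Omega^1_X$.

The conditions $(x_{i-1},x_i)\in\Sigma_{s_i}$ and the graph of $q_J$ meet transversally in $X^{m+1}\times X_J$, with intersection $\Sigma$. Restricting to the zero section sets the first and last covectors to zero. By base change, $\sM_0$ is therefore the pushforward of a Koszul complex twisted by $\O(\lfloor D^\lambda\rfloor)\otimes x_m^*\O(-\rho)$. It is the Koszul complex of the linear map
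$$\delta(\xi_1,\dots,\xi_m)=(-\xi_1,\ \xi_1-\xi_2,\ \dots,\ \xi_{m-1}-\xi_m,\ \xi_m)$$
on the total space of the first bundle in the sequence
$$0\to\bigoplus_{i=1}^m x_i^*\Omega^1_X\xrightarrow{\ \delta\ }\Big(\bigoplus_{i=1}^m\Omega^1_{\Sigma_{s_i}}(\log\Delta)\Big)\oplus x_m^*\Omega^1_X\to\Omega^1_\Sigma(\log D)\to0.$$
This sequence of bundles on $\Sigma$ is exact, because $\Sigma$ is an iterated fibre product over $X$, and $\Sigma_s$ and $\Delta$ are smooth over $X$ by either projection. Hence the cohomology of the Koszul complex in degree $-i$ is $\Omega^i(\log D)^\vee$, placed on the zero section. Finally, (\ref{eq:BS}) gives
$$\Omega^i(\log D)^\vee\otimes x_m^*\O(-\rho)\cong\Omega^{n-i}(\log D)\otimes x_0^*\O(\rho).$$

{\bf Step 2.} We show that $\sM_0$ has Tor-amplitude in $[-d,0]$.

The map $x_0:\Sigma\to X$ is Zariski locally trivial, and its fibre is Frobenius split \cite[Theorem 2.2.3]{BK}. So Proposition \ref{prop:vanishing} applies to $\pi$.

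Let $\mu\in\Lambda_J$ be ample on $X_J$. No $\gamma_i$ lies in $\Phi_J$, so all coefficients of $D^\mu$ are positive. By (\ref{eq:BS}), both $D^\lambda$ and $D^\mu$ are $\Q$-linearly equivalent to pullbacks from $V$. Thus for rational $0<\epsilon'\ll\epsilon\ll1$ the two divisors
$$H_\pm=\pm(D^\lambda+\epsilon D^\mu)+\epsilon'H_0$$
are $\pi$-ample. Their round-downs are $\lfloor H_+\rfloor=\lfloor D^\lambda\rfloor$ and $\lfloor H_-\rfloor=-\lfloor D^\lambda\rfloor-D$. By Proposition \ref{prop:vanishing}, every $\sR_i(\lfloor H_\pm\rfloor)$ lies in degrees $\le0$. On the other hand, Grothendieck duality gives
$$\sR_i(\lfloor H_+\rfloor)^\vee\cong\sR_{n-i}(\lfloor H_-\rfloor)\otimes\omega_V^{-1}[-d].$$
So $\sM_0$ lies in degrees $\le0$ and its dual lies in degrees $\le d$, as required.

{\bf Step 3.} The locus where $\sM$ fails to have Tor-amplitude in $[-d,0]$ is closed. It is stable under scaling the fibres over $V$, since all our kernels are equivariant for scaling. If it were nonempty, it would contain a point of the zero section in some characteristic $p>0$. By Step 2 it is empty.

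The support of $\sM$ lies in the locus where the two maps $\xi$ to $\g^*$ agree. Fix a geometric point of $A_J$ and a point of $V$, with stabilizers $\mathfrak b$ and $\p$ for its two coordinates. Then $\xi$ is prescribed on $\mathfrak b+\p$. A count of roots shows that the codimension of $\mathfrak b+\p$ in $\g$ equals the codimension of the $G$-orbit of this point in $V$. There are finitely many orbits, so the support has codimension at least $d$ in each fibre over $A_J$, and hence in the total space.

By the acyclicity lemma \cite[Lemme I.1.8]{PS}, a perfect complex on a regular scheme with Tor-amplitude in $[-d,0]$ and support of codimension at least $d$ is a Cohen--Macaulay sheaf. This applies to $\sM$. It also applies to the derived restriction of $\sM$ to each fibre over $A_J$, which gives flatness.
\end{proof}

We call $\lambda\in\Lambda_J\otimes\Q$ \emph{generic} (for $J$) if $\la\lambda,\gamma^\vee\ra\notin\Z$ for every root $\gamma\notin\Phi_J$. Such $\lambda$ exist for every $J$.

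\begin{Corollary}\label{cor:braid}
Up to isomorphism, $\sT_w^\lambda:=\sT_{\underline w}^\lambda$ does not depend on the reduced expression. Moreover
\begin{equation}\label{eq:cocycle}
\sT_v^{w\lambda}*\sT_w^\lambda\cong\sT_{vw}^\lambda
\end{equation}
if $\ell(vw)=\ell(v)+\ell(w)$. If $\lambda$ is generic for the empty set then (\ref{eq:cocycle}) holds for all $v,w$.
\end{Corollary}

\begin{proof}
The positive coroots are primitive and pairwise non-proportional linear forms on $A$, so they define distinct prime divisors. Let $U\subset A$ be the open set where at most one of them vanishes. Its complement has codimension at least two. (This can fail modulo $p$, and is one reason for working over $\Z$.) By Proposition \ref{prop:CM} with $J$ empty, $\sT^\lambda_{\underline w}$ is a sheaf flat over $A$. It is therefore the underived pushforward of its restriction to $U$.

Near any point of $U$, all but at most one of the $Z_{s_i}$ are graphs of isomorphisms. So over $U$ the product $Z_{s_1}\times_{\tY}\dots\times_{\tY}Z_{s_m}$ is Tor-independent and maps isomorphically onto the graph closure $\tZ_w\subset\tY\times\tY$. The divisor of $\gamma_i^\vee$ on it has two components. The pullback of $D_i$ is the one not contracted by the projection to $\tY$, which we call $\Delta_{\gamma_i}$. Thus over $U$
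$$\sT^\lambda_{\underline w}\cong\O_{\tZ_w}\Big(\sum_{\gamma>0,\ w\gamma<0}\lfloor\la\lambda,\gamma^\vee\ra\rfloor\Delta_\gamma\Big),$$
and the right side depends only on $w$.

When lengths add, (\ref{eq:cocycle}) follows by concatenating words. If $\lambda$ is generic then $\sT_s^{s\lambda'}*\sT_s^{\lambda'}\cong\one$ for all $\lambda'\in W\lambda$, by Lemma \ref{lem:simple}(1). This gives (\ref{eq:cocycle}) for $v=s$ also when $\ell(sw)<\ell(w)$. The general case follows by induction on $\ell(v)$.
\end{proof}

\section{Equivalences of stratified Atiyah and Mukai flops}\label{sec:main}

We now pass from $\tY$ to $\tY_I$. The descent statement that we use is Lemma \ref{lem:descent}, at the end of this section.

\begin{Theorem}\label{thm:main}
Let $I,J\subset\Pi$ and $w\in W$ satisfy $w(J)=I$, and let $\lambda\in\Lambda_J\otimes\Q$ be generic. There is a coherent sheaf $\sK_w^\lambda$ on $\tY_I\times\tY_J$, unique up to isomorphism, such that
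\begin{equation}\label{eq:def}
\sC_I*\sK_w^\lambda\cong\sT_w^\lambda*\sC_J.
\end{equation}
It has the following properties.
\begin{enumerate}
\item We have $\sK_1^\lambda\cong\one$, and $\sK_v^{w\lambda}*\sK_w^\lambda\cong\sK_{vw}^\lambda$ for every $v$ with $v(I)\subset\Pi$.
\item $\sK_w^\lambda$ is a maximal Cohen--Macaulay sheaf of rank one on $\tZ_w$, flat over $A_J$.
\item For every noetherian scheme $R$ over $A_J$, the pullback of $\sK_w^\lambda$ induces an equivalence
$$D^b(\tY_J\times_{A_J}R)\xrightarrow{\ \sim\ }D^b(\tY_I\times_{A_J}R),$$
whose inverse is induced by the pullback of $\sK_{w^{-1}}^{w\lambda}$.
\end{enumerate}
\end{Theorem}

\begin{proof}
By Proposition \ref{prop:CM}, $\sM=\sT_w^\lambda*\sC_J$ is a sheaf. Let $s\in I$ and put $t=w^{-1}sw\in J$. Then $sw=wt$ has length $\ell(w)+1$, while $t$ fixes $\lambda$ and $s$ fixes $w\lambda$. Corollary \ref{cor:braid} and Lemma \ref{lem:simple}(2) give
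$$\O_{Z_s}*\sM\cong\sT_{sw}^\lambda*\sC_J\cong\sT_w^\lambda*\O_{Z_t}*\sC_J\cong\sM[1].$$
Lemma \ref{lem:descent} now provides $\sK_w^\lambda$. It is unique because $\sC_I*(-)$ is fully faithful on sheaves.

(1) The first claim is clear. The positive roots made negative by $w$ or $vw$ lie outside $\Phi_J$, and those made negative by $v$ lie outside $\Phi_I$. So the three kernels in (\ref{eq:cocycle}) do not change when $\lambda$ is moved slightly inside $\Lambda\otimes\Q$. Hence (\ref{eq:cocycle}) holds, by the last part of Corollary \ref{cor:braid}. Using (\ref{eq:def}) we get
$$\sC_{v(I)}*\sK_v^{w\lambda}*\sK_w^\lambda\cong\sT_v^{w\lambda}*\sT_w^\lambda*\sC_J\cong\sC_{v(I)}*\sK_{vw}^\lambda.$$
Since $\sC_{v(I)}*(-)$ is exact and fully faithful on sheaves, $\sK_v^{w\lambda}*\sK_w^\lambda$ is a sheaf isomorphic to $\sK_{vw}^\lambda$.

(2) Up to a twist, $\sM$ is the pullback of $\sK_w^\lambda$ along a smooth surjection. So $\sK_w^\lambda$ is Cohen--Macaulay and flat over $A_J$, and it lives on $\tY_I\times_{A_J}\tY_J$.

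On each factor of the convolution $\sM$, a function on $\g^*$ acts in the same way through either projection. The same is then true on $\sM$ and on $\sK_w^\lambda$. So over the generic point of $A_J$, both $\sK_w^\lambda$ and $\sK_{w^{-1}}^{w\lambda}$ are sheaves on the graph of the flop. By (1) their tensor product is the structure sheaf, so they are line bundles there. By flatness, $\sK_w^\lambda$ is annihilated by the ideal of the closure $\tZ_w$.

(3) By (1), the two relative convolutions of $\sK_w^\lambda$ and $\sK_{w^{-1}}^{w\lambda}$ push forward to $\one$ under closed embeddings. They are therefore isomorphic to $\one$ as relative kernels, and this is preserved by base change. The pulled back kernels are perfect with support proper over both factors, so they preserve $D^b$.
\end{proof}

By the proof of Lemma \ref{lem:descent}, $\sK_w^\lambda$ is the pushforward of the line bundle
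$$\O(\lfloor D^\lambda\rfloor)\otimes x_0^*\O(\rho)\otimes x_m^*\O(-\rho)$$
from the derived fibre product $Z_{s_1}\times_{\tY}\dots\times_{\tY}Z_{s_m}\times_{\tY}C_J$ to $X_I\times\g^*\times\tY_J$.

\begin{Corollary}\label{cor:mukai}
Let $G$ be a split reductive group over any field, and let $P,Q$ be parabolic subgroups with a common Levi subgroup. Then there is an equivalence $D^b(T^*(G/Q))\cong D^b(T^*(G/P))$ whose kernel is a Cohen--Macaulay sheaf.
\end{Corollary}

\begin{proof}
The flag varieties do not change if we replace $G$ by the simply connected cover of its derived group. Now take $R$ in Theorem \ref{thm:main} to be the origin of $A_J$ over the given field. A Cohen--Macaulay sheaf which is flat over $A_J$ has Cohen--Macaulay fibres.
\end{proof}

\begin{Lemma}\label{lem:descent}
Let $\sM$ be a coherent sheaf on $\tY\times\tY_J$ such that $\O_{Z_s}*\sM\cong\sM[1]$ for all $s\in I$. Then $\sM\cong\sC_I*\sK$ for a coherent sheaf $\sK$ on $\tY_I\times\tY_J$.
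\end{Lemma}

\begin{proof}
View $\sM$ as a sheaf on $X\times\g^*\times\tY_J$, and write $q_s$ and $q_I$ also for the base changes of these maps to this product. The two maps from $Z_s$ to $X_s\times\g^*$ agree, and $p_{1*}\O_{Z_s}\cong\O_{\tY}$. Hence for $s\in I$
$$q_{s*}\sM[1]\cong q_{s*}p_{0*}p_1^*\sM\cong q_{s*}p_{1*}p_1^*\sM\cong q_{s*}\sM.$$
A bounded complex isomorphic to its own shift is zero, so $q_{s*}\sM=0$. Since $q_s$ is a $\P^1$-bundle on whose fibres $\O(\rho)$ has degree one, the sheaf $\sN=\sM\otimes\O(\rho)$ satisfies $q_s^*q_{s*}\sN\cong\sN$.

Compose the functors $q_s^*q_{s*}$ along a reduced expression for the longest element of the Weyl group of $\Phi_I$. The corresponding Bott--Samelson map to $X\times_{X_I}X$ pushes $\O$ forward to $\O$. This holds over every field by \cite[Theorem 3.3.4]{BK}, and hence over $\Z$. So the composite functor is $q_I^*q_{I*}$, and $\sN\cong q_I^*\sK$ with $\sK=q_{I*}\sN$. By faithful flatness $\sK$ is a sheaf.

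It remains to see that $\sK$ lives on $\tY_I\times\tY_J$. The preimage under $q_I$ of its scheme-theoretic support lies in $\tY\times\tY_J$. So at a point of this support with first coordinates $(gP_I,\xi)$, valued in any ring, $g^{-1}\xi$ kills all $P_I(\Z)$-conjugates of the root spaces in $\mathfrak b$. These conjugates span $\p_I'$. Indeed, they include all root spaces of $\p_I$, and conjugating $e_{-\alpha}$ by $\exp(e_\alpha)$ gives $e_{-\alpha}+h_\alpha-e_\alpha$.
\end{proof}

\section{The kernel as the pushforward of a line bundle}\label{sec:formula}

\subsection{Twists and duals}

The explicit formula comes from two symmetries of the kernels, which hold in every type.

\begin{Lemma}\label{lem:dual}
For $\mu\in\Lambda_J$ we have $\sK_w^{\lambda+\mu}\cong\sK_w^\lambda\otimes\O(-w\mu,\mu)$. Up to a shift, the derived dual of $\sK_w^\lambda$ on $\tY_I\times\tY_J$ is $\sK_w^{-\lambda}\otimes(\omega_{X_I}\boxtimes\omega_{X_J}^{-1})$.
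\end{Lemma}

\begin{proof}
The first claim follows by applying (\ref{eq:basic}) to each factor of $\sT_w^\lambda$.

For the second we ignore shifts. The canonical bundles of $\tY$ and $\tY_I$ are trivial, so Grothendieck duality gives $(\sP*\sQ)^\vee\cong\sP^\vee*\sQ^\vee$. By Lemma \ref{lem:Zs}, $\omega_{Z_s}\cong\O(E)\cong\O(-\Delta)$. Since $\lfloor-c\rfloor=-\lfloor c\rfloor-1$ for $c\notin\Z$, this gives $(\sT_w^\lambda)^\vee\cong\sT_w^{-\lambda}$. Also $\omega_{C_J}\cong\O(-2\rho)\otimes\omega_{X_J}^{-1}$, so $\sC_J^\vee\cong\sC_J\otimes\omega_{X_J}^{-1}$, and likewise for $I$. Now dualize (\ref{eq:def}) and use uniqueness.
\end{proof}

\subsection{Types $A$, $D$ and $E_{6,I}$}

Let $X_I$ be a Grassmannian $\G(k,N)$, a spinor variety of $\operatorname{Spin}_{2N}$, or the variety $E_6/P_1$. Take $J=-w_0(I)$ and $w=w_0w_J$, where $w_0$ and $w_J$ are the longest elements for $\Pi$ and $J$. The ample generators $\varpi_I\in\Lambda_I$ and $\varpi_J\in\Lambda_J$ are minuscule, and $w\varpi_J=-\varpi_I$. In particular $\varpi_J/2$ is generic. We write $\tZ=\tZ_w$, and $x$ for the coordinate on $A_J=\A^1$.

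The pairing between the two minuscule representations gives an invariant section $f$ of $\O(\varpi_I,\varpi_J)$ on $V=X_I\times X_J$. The $G$-orbits in $V$ are $O_0,\dots,O_r$, where $f$ vanishes to order $l$ along $O_l$. In type $A$, for example, $O_l$ consists of the pairs of subspaces meeting in dimension $l$.

Let $j:\tZ^o\to\tZ$ be the smooth locus of $x:\tZ\to\A^1$. Let $Z_l^o\subset\tZ^o$ be the closure of its intersection with the conormal bundle of $O_l$. Here and below we reverse the sign of covectors on $X_J$.

\begin{Theorem}\label{thm:formula}
Put $b_l=\binom{l+1}{2}$ in type $A$, $b_l=l^2$ in type $D$, and $(b_0,b_1,b_2)=(0,1,5)$ in type $E_{6,I}$. Then
$$j_*\O_{\tZ^o}\Big(\sum_l b_l[Z_l^o]\Big)$$
is isomorphic to $\sK_w^{\varpi_J/2}$, up to a line bundle pulled back from $X_I\times X_J$. Its formation commutes with base change from $\Z$ to any field. In particular, it is Cohen--Macaulay and induces an equivalence $D^b(\tY_J)\cong D^b(\tY_I)$, both over $\Z$ and over every field.
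\end{Theorem}

\begin{proof}
{\bf Step 1.} We describe $\tZ$ in coordinates. Trivialize $V\to X_I$ over a big cell using the action of $G$. Then $f$ becomes a Pl\"ucker coordinate on $X_J$. On the big cell centred at a $T$-fixed point, the Pl\"ucker coordinates are the minors of a matrix in type $A$, and the sub-Pfaffians of an alternating matrix in type $D$. In type $E_{6,I}$ they are the constant $1$, the $16$ coordinates and the $10$ spinor quadrics.

So around a $\Z$-point of $O_l$ there is a chart $M_l\times\A^e$ in which $O_l=\{0\}\times\A^e$ and $f=\nu(u)$ with $u\in M_l$. Here $M_0=0$, and the other spaces $M_l$ and their dimensions $c_l$ are as follows.
$$\begin{array}{c|c|c|c}
\text{type}&M_l&\nu&c_l\\ \hline
A&l\times l\text{ matrices}&\text{determinant}&l^2\\
D&\text{alternating }2l\times2l\text{ matrices}&\text{Pfaffian}&l(2l-1)\\
E_{6,I},\ l=1&\A^1&u&1\\
E_{6,I},\ l=2&\A^8&\text{split quadratic form}&8
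\end{array}$$
In each case $\nu$ has degree $l$ and $2b_l=c_l+l$.

Let $\nu^*$ be the polynomial of the same kind on $M_l^*$. Up to signs and transposition, $d\log\nu$ is $u\mapsto u^{-1}$, or $u\mapsto u/\nu(u)$ for the quadratic form. So over $\Z$ it is an isomorphism $\{\nu\ne0\}\to\{\nu^*\ne0\}$, homogeneous of degree $-1$, and $\nu^*(d\log\nu)=\pm1/\nu$. Call its inverse $\iota$.

We have $\tY_I=T^*(G/\ker\varpi_I)/\G_m$, with $\xi$ and $a$ as moment maps, and likewise for $J$. Since $f$ is invariant of bidegree $(1,1)$, the covectors $x\,d\log f$ lie in $\tY_I\times_{\A^1}\tY_J$ and have the same $\xi$ in both factors. By dimension they are dense in $\tZ$. In our chart, $\tZ$ is therefore $\A^e$ times the closure of
$$\{(u,v,x)\in M_l\times M_l^*\times\G_m:\nu(u)\ne0,\ v=x\,d\log\nu(u)\}.$$
The relation $\nu(u)\nu^*(v)=\pm x^l$ and $G$-equivariance show that the part of $\tZ$ where $x\ne0$ is $O_0\times\G_m$. The part where $x=0$ lies set-theoretically in the union of the conormal bundles of the $O_l$.

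Where $\nu^*(v)\ne0$, the closure is given by $u=x\,\iota(v)$. It is smooth over $\A^1$, and its central fibre is an open subset of the conormal bundle of $O_l$ which is dense in every characteristic. So the $Z_l^o$ are prime divisors, and $\tZ\setminus\tZ^o$ has codimension at least two, both over $\Z$ and over every field. Moreover, up to units, $f=x^l$ and the Jacobian of $(v,x)\mapsto(u,x)$ is $x^{c_l}$. Thus
\begin{equation}\label{eq:divisors}
\operatorname{div}(x)=\sum_l[Z_l^o],\qquad\operatorname{div}(f)=\sum_l l\,[Z_l^o],\qquad\omega_{\tZ^o}\equiv\sum_l c_l[Z_l^o],
\end{equation}
where $\equiv$ denotes equality in $\Gamma=\operatorname{coker}(\Pic V\to\Pic\tZ^o)$.

{\bf Step 2.} We show that $\Gamma$ is torsion-free. Since $\Pic V$ surjects onto $\Pic(O_0\times\G_m)$, the classes $[Z_l^o]$ generate $\Gamma$. The complement of $O_0$ in $V$ is the ample prime divisor $\{f=0\}$. So a line bundle on $V$ which becomes trivial on $O_0\times\G_m$ is a multiple of this divisor, and the units on $O_0\times\G_m$ are $\pm x^i$. Hence the relations among the $[Z_l^o]$ are generated by the first two divisors in (\ref{eq:divisors}). It follows that $\Gamma$ is free on $[Z_2^o],\dots,[Z_r^o]$.

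{\bf Step 3.} By Theorem \ref{thm:main}(2), $\sK_w^{\varpi_J/2}$ restricts to a line bundle $\sL$ on the regular scheme $\tZ^o$, and it equals $j_*\sL$. The same holds after base change to a field, because the sheaf remains Cohen--Macaulay.

By the first part of Lemma \ref{lem:dual}, $\sK_w^{\varpi_J/2}$ and $\sK_w^{-\varpi_J/2}$ have the same class in $\Gamma$. The second part then gives $\omega_{\tZ^o}\otimes\sL^{-1}\equiv\sL$. Using (\ref{eq:divisors}) we find
$$\sL^{\otimes2}\equiv\sum_l c_l[Z_l^o]\equiv\sum_l(c_l+l)[Z_l^o]=2\sum_l b_l[Z_l^o].$$
By Step 2 we may divide by two.
\end{proof}

\section{General remarks}\label{sec:remarks}

\subsection{Cautis's equivalence}

The components of the central fibre are numbered in the opposite order in \cite{C1}. For $2k\le N$, the component called $Z_s(k)$ there corresponds to our $Z^o_{k-s}$. The difference $\binom{k-l+1}{2}-\binom{l+1}{2}$ is an affine function of $l$ with integer coefficients. So by (\ref{eq:divisors}), the kernel of \cite[Theorem 4.1]{C1} is the complex fibre of ours, up to line bundles from the two factors.

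The proof of Theorem \ref{thm:formula} also explains the choice of line bundle discussed in \cite[Section 5.1]{C1}. Modulo $\Pic(X_I\times X_J)$, it is the unique square root of the canonical bundle of $\tZ^o$.

\subsection{Equivariance and families}

The sheaves $\O_{Z_s}(e\Delta)$ and $\sC_J$ are equivariant for $G\times\G_m$, where $\G_m$ scales $\xi$. Hence so is $\sK_w^\lambda$. Its equivariant convolutions with $\sK_{w^{-1}}^{w\lambda}$ are equivariant line bundles on the diagonals, so it also induces an equivalence of equivariant derived categories. For the same reason, Theorem \ref{thm:main}(3) remains true after twisting both sides by a $G$-torsor on $R$.

\subsection{The remaining types}

Theorem \ref{thm:main} includes type $E_{6,II}$ and all non-maximal parabolic subgroups, but we do not obtain a closed formula like that of Theorem \ref{thm:formula} for them. The kernel is a line bundle on the regular locus of $\tZ_w$. It is the pushforward of this line bundle whenever $\tZ_w$ is regular in codimension one. We do not know whether that is always the case.

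\end{document}
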